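\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[width=15.00cm, height=22.00cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cin}{\mathcal{C}^\infty}
\newcommand{\mx}{\mathfrak{X}}
\newcommand{\E}{\underline{E}}
\newcommand{\A}{\underline{A}}
\newcommand{\diff}{\mathrm{d}}
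\newcommand{\pd}[1]{\frac{\partial}{\partial #1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\title[A Newlander--Nirenberg theorem for Lie $n$-algebroids]{A Newlander--Nirenberg theorem for Lie $n$-algebroids and their representations up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the structure of elliptic Lie $n$-algebroids, i.e.~of the complex Lie $n$-algebroids whose adjoint module is an elliptic complex. Each of them is shown to be the restriction of a holomorphic Lie $n$-algebroid on a complexification of its base. Near any point, it is the product of a de Rham complex with the Dolbeault complex of a holomorphic Lie $n$-algebroid, whose germ is unique. No constant rank assumption is made. The representations up to homotopy are shown to be holomorphic as well, both globally and locally. As applications, the Newlander--Nirenberg theorem is extended to singular foliations, elliptic Dirac structures in arbitrary Courant algebroids are put in normal form, and every generalised complex manifold is shown to be real analytic.
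\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Lie $n$-algebroid is a graded manifold $\M$ of degree $n$ with a homological vector field $\Q$. Lie algebroids are the case $n=1$, Courant algebroids give examples with $n=2$, and singular foliations give examples of all degrees \cite{LLS}. Jotz Lean, Mehta and Papantonis \cite{JMP} developed the representation theory of these objects, building on the case of Lie algebroids \cite{AC,GM}. Their central example is the adjoint module, which consists of the vector fields on $\M$ with the differential $[\Q,\cdot\,]$. It describes the infinitesimal symmetries and deformations of $\Q$, so one expects its properties to govern the structure of $\M$ itself.

The property studied here is ellipticity. With real coefficients, the adjoint module is an elliptic complex only if the anchor is surjective. Generalised geometry, however, leads to Lie $n$-algebroids with complex coefficients. Their anchor $\rho\colon A_1\to T_\C M$ takes values in the complexified tangent bundle of a smooth manifold, and ellipticity means that
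\[
\rho(A_1)+\overline{\rho(A_1)}=T_\C M .
\]
This class contains complex manifolds, transversely holomorphic foliations and generalised complex manifolds. The rank of the anchor may jump from point to point.

There is a simple way to produce examples. Take a holomorphic Lie $n$-algebroid with coordinates $w=(z,\xi)$, where $z\in\C^m$ and the $\xi$ have positive degrees, and with homological vector field $\sum X^\alpha(w)\,\partial/\partial w^\alpha$. On $\C^m\times\R^k$, adjoin the generators $\diff\bar z$ and $\diff t$ and set
\begin{equation}\label{eq:intro}
\Q=\bar\partial+\diff_t+\sum_\alpha X^\alpha(w)\pd{w^\alpha}.
\end{equation}
The structure functions of a general elliptic Lie $n$-algebroid are only smooth, and its base has no given complex coordinates. This leads to the following problem.

\begin{question*}
Is every elliptic Lie $n$-algebroid locally of the form \eqref{eq:intro}, and are its representations up to homotopy holomorphic?
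\end{question*}

This paper answers both parts affirmatively, for all $n$ and at all points (Theorems \ref{thm:normal} and \ref{thm:localrep}). If the anchor of the holomorphic model is required to vanish at the origin, then its germ is unique (Theorem \ref{thm:unique}). The local classification of elliptic Lie $n$-algebroids is therefore the same problem as that of holomorphic ones.

These statements are deduced from a global one. Every elliptic Lie $n$-algebroid, over a compact or non-compact base, is isomorphic to a real analytic one, and so it extends to a holomorphic Lie $n$-algebroid on a Stein manifold (Theorem \ref{thm:analytic}). Its representations up to homotopy extend as well, with the same cohomology (Theorem \ref{thm:rep}). One application does not mention graded geometry at all: an elliptic singular foliation is holomorphic in suitable local coordinates if and only if it locally has a finite free resolution (Theorem \ref{thm:fol}).

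The proof fixes a gauge in which $\Q$ solves an analytic elliptic system. There are two difficulties. The gauge transformations have symmetries of their own, so the naive gauge condition is not a determined equation. More seriously, the degree $0$ part of the adjoint module consists of \emph{complex} vector fields, which have no flows. Their imaginary parts are traded for changes of frame. This appears to cost a derivative, but the identity $\Q^2=0$ removes the loss; see \eqref{eq:noloss}.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects the classical facts on analytic manifolds and elliptic systems that are needed. Section \ref{sec:elliptic} defines elliptic Lie $n$-algebroids and their representations. Section \ref{sec:gauge} proves a general gauge fixing result, and Section \ref{sec:analytic} derives the global theorems from it. Section \ref{sec:local} establishes the local normal form, its uniqueness, and the local description of representations. Finally, Section \ref{sec:appl} treats singular foliations, Dirac structures and generalised complex manifolds.

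\subsection*{Relation to other work}
For $n=1$ and an injective anchor, Theorem \ref{thm:normal} is the theorem of Newlander and Nirenberg \cite{NN}, together with its extension by Nirenberg to elliptic involutive structures \cite{Nir57}. For the Lie algebroid $T^{0,1}M$ of a complex manifold, Theorem \ref{thm:localrep} is due to Koszul and Malgrange \cite{KM} for vector bundles and to Block \cite{Block} for complexes; see also Pali \cite{Pali}.

The closest earlier result with an anchor of varying rank is due to Bailey \cite{Bailey}. He showed by a Nash--Moser argument that a generalised complex manifold is locally the product of a symplectic and a holomorphic Poisson manifold. Bailey and Gualtieri \cite{BG} proved that the Poisson germ is unique. Elliptic Lie algebroids were considered by Block \cite{Block} and Weinstein \cite{Weinstein}, and Aguero \cite{Aguero} split off the real directions of a complex Lie algebroid under a regularity assumption. Weinstein proposed to integrate \emph{analytic} complex Lie algebroids through their holomorphic extensions. Theorem \ref{thm:analytic} shows that in the elliptic case analyticity is no restriction. To the author's knowledge, Theorems \ref{thm:analytic}, \ref{thm:normal} and \ref{thm:unique} are new already for $n=1$.

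The idea of reducing an integrability problem to the analytic case by an elliptic gauge condition comes from Malgrange's proof of the Newlander--Nirenberg theorem \cite{Mal69}. The approximation scheme in Lemma \ref{lem:approx} is modelled on Whitney's \cite{Whitney}. Lemma \ref{lem:split} is a holomorphic version of the known splitting theorems \cite{Dufour,BBLM}, and the flow in the proof of Theorem \ref{thm:unique} is the one in the homotopy lemma of \v{S}evera and \v{S}ira\v{n} \cite{SS}.

\section{Preliminaries}\label{sec:prelim}

This section states the classical results on which the paper relies. Manifolds are Hausdorff and second countable, vector bundles have finite rank, and \emph{analytic} means real analytic.

\subsection{Analytic manifolds and bundles}\label{sec:anal}

The following facts go back to Whitney and Grauert; see \cite{Grauert,Hirsch}.
\begin{enumerate}
\item A smooth manifold has a compatible analytic structure, and an analytic manifold is a closed analytic submanifold of some $\R^N$.
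\item A smooth vector bundle over an analytic manifold is isomorphic to an analytic one. An analytic vector bundle is an analytic direct summand of a trivial bundle, so it has analytic metrics and connections.
\item The analytic sections of an analytic fibre bundle are dense in the smooth ones for the Whitney $C^r$ topology. The basic open sets of this topology are defined by requiring the $r$-jet to lie in an open subset of the jet bundle.
\item An analytic manifold $M$ has a complexification $M_\C$, in which it has a basis of Stein neighbourhoods. Analytic bundles and maps extend holomorphically to such a neighbourhood.
\end{enumerate}

\subsection{Nonlinear elliptic operators}

Let $V$ and $W$ be vector bundles over $M$. In this subsection and in Section \ref{sec:gauge}, complex bundles are regarded as real ones. An \emph{operator of order $r$} from $V$ to $W$ is a map $P(u)=f\circ j^ru$, where $f$ is a smooth fibre preserving map from an open subset of $J^rV$ to $W$. It is \emph{analytic} if $f$ is analytic. Its linearisation at $u$ is written $P'_u$.

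At a real covector $\zeta$, the symbol of $\sum a^i\partial_i+\ldots$ is $\sum a^i\zeta_i$, and that of $\sum a^{ij}\partial_i\partial_j+\ldots$ is $-\sum a^{ij}\zeta_i\zeta_j$. Thus, if two first order operators $\ell_1,\ell_2$ have symbols $a_1,a_2$, then $\ell_1\ell_2^*$ has symbol $a_1a_2^*$. Here adjoints are taken with respect to metrics on $M$ and on the bundles. A second order operator $P$ from $V$ to $V$ is \emph{elliptic} at a $2$-jet if the symbol $\sigma_\zeta$ of its linearisation there is invertible for all $\zeta\neq0$. It is \emph{strongly elliptic} if $\langle\sigma_\zeta v,v\rangle>0$ for all $\zeta\neq0$ and $v\neq 0$.

\begin{theorem}[{\cite{ADN}, \cite[Chapter 6]{Morrey}}]\label{thm:pde}
Let $P$ be a second order operator from $V$ to $V$.
\begin{enumerate}[(i)]
\item Let $u$ be locally of H\"older class $C^{2,1/2}$, and let $P$ be elliptic along $j^2u$. If $P(u)$ is smooth, then $u$ is smooth. If $P$ and $P(u)$ are analytic, then $u$ is analytic.
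\item Let $P$ be linear and strongly elliptic, and let $\Omega\subset M$ be a relatively compact open set with smooth, possibly empty, boundary. Then
\[
P\colon C^{2,1/2}_0(\overline\Omega,V)\to C^{0,1/2}(\overline\Omega,V)
\]
has a finite dimensional kernel, and its image is the $L^2$-orthogonal complement of a finite dimensional space of smooth sections. The subscript $0$ means vanishing on $\partial\Omega$.
\end{enumerate}
\end{theorem}

\section{Elliptic Lie $n$-algebroids}\label{sec:elliptic}

This section adapts the notions of \cite{JMP} to complex coefficients and computes the symbol of a differential graded module.

\subsection{Complex, analytic and holomorphic Lie $n$-algebroids}

\begin{definition}
A \emph{complex Lie $n$-algebroid} $(\M,\Q)$ over a smooth manifold $M$ is a graded complex vector bundle $\A=A_1[1]\oplus\ldots\oplus A_n[n]$, together with a $\C$-linear derivation $\Q$ of degree $1$ of the sheaf $\cin(\M)=\Gamma(\underline S(\A^*))$, such that $\Q^2=0$. An \emph{isomorphism} is a diffeomorphism of the bases with an isomorphism of sheaves of differential graded algebras extending the pull-back of functions. It need not respect the splitting $\A$.
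\end{definition}

The functions of degree $0$ are the smooth complex functions on $M$, and the sections of $A_i^*$ have degree $i$. A \emph{chart} consists of coordinates on $M$ and free local generators of positive degrees. The \emph{anchor} $\rho\colon A_1\to T_\C M$ is defined by $\Q f=\rho^*\diff f$.

\begin{definition}
A complex Lie $n$-algebroid is \emph{elliptic} if $\rho^*\zeta\neq0$ for every non-zero real covector $\zeta$.
\end{definition}

By linear algebra, this is equivalent to $\rho(A_1)+\overline{\rho(A_1)}=T_\C M$. It is also equivalent to the surjectivity of the imaginary part $\Ima\rho\colon A_1\to TM$.

A complex Lie $n$-algebroid is \emph{analytic} if $M$ and $\A$ are analytic and $\Q$ preserves analytic sections. A \emph{holomorphic Lie $n$-algebroid} is defined in the same way, with a complex manifold, holomorphic bundles and a derivation of the sheaf of holomorphic sections. By \S\ref{sec:anal}, an analytic Lie $n$-algebroid is the restriction of a holomorphic Lie $n$-algebroid $\M_\C$ on a Stein neighbourhood of $M$ in $M_\C$.

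\begin{example}[Dolbeault models]\label{ex:model}
Let $\N$ be a holomorphic Lie $n$-algebroid over an open set $U\subset\C^m$, with a chart $w=(z^j,\xi^a)$ and homological vector field $\sum X^\alpha(w)\,\partial/\partial w^\alpha$. On $U\times\R^k$, write
\[
y=(\bar z^1,\ldots,\bar z^m,t^1,\ldots,t^k),
\]
and adjoin to the $\xi^a$ generators $\theta^1,\ldots,\theta^{m+k}$ of degree $1$. Then
\begin{equation}\label{eq:model}
\Q=\sum_i\theta^i\pd{y^i}+\sum_\alpha X^\alpha(w)\pd{w^\alpha}
\end{equation}
defines an analytic elliptic Lie $n$-algebroid $\N^{(k)}$. This is the precise meaning of \eqref{eq:intro}. Its complexification is given by the same formula, with $y$ regarded as independent of $z$. For $n=1$ and $k=0$ the construction appears in \cite{LSX}.
\end{example}

\subsection{Representations up to homotopy and the adjoint module}

As in \cite{JMP}, a \emph{DG $\M$-module} is a locally free graded $\cin(\M)$-module $\mathscr E$ of finite rank, with an operator $\D$ of degree $1$ such that $\D^2=0$ and
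\[
\D(f\eta)=\Q(f)\eta+(-1)^{|f|}f\D(\eta).
\]
A \emph{representation up to homotopy} is a DG module of the form $\cin(\M)\otimes\Gamma(\E)$, for a graded complex vector bundle $\E$. The morphisms from $\E$ to $\underline F$ form a complex, namely the representation on $\underline{\Hom}(\E,\underline F)$. In this way the representations form a DG category. Analytic and holomorphic representations are defined likewise.

The \emph{adjoint module} $\mx(\M)$ consists of the $\C$-linear graded derivations of $\cin(\M)$, with the differential $[\Q,\cdot\,]$. In a chart it is freely generated by the coordinate vector fields.

Each homogeneous part of a DG module is the sheaf of sections of a vector bundle, and $\D$ is a first order operator between these bundles.

\begin{lemma}\label{lem:symbol}
The symbol of $\D$ at $\zeta$ is the multiplication by $\rho^*\zeta$. If $\M$ is elliptic, then the symbol sequence of every DG $\M$-module is exact for all real $\zeta\neq0$.
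\end{lemma}

\begin{proof}
The first claim is the identity $[\D,f]=\rho^*\diff f$ for functions $f$ on $M$. The fibre of the module at $x$ has the form $\underline S(\A_x^*)\otimes\E_x$. Choose $a\in (A_1)_x$ with $\langle\rho^*\zeta,a\rangle=1$. The contraction with $a$ is then a contracting homotopy.
\end{proof}

In particular, $\M$ is elliptic if and only if its adjoint module is an elliptic complex.

\section{Gauge fixing}\label{sec:gauge}

This section shows that a solution of an analytic equation which is elliptic modulo gauge transformations can be transformed into an analytic solution. Throughout, $M$ is an analytic manifold, and all bundles and metrics are analytic.

\subsection{An approximation lemma}

\begin{lemma}\label{lem:approx}
Let $P$ be a smooth second order operator from $V$ to $V$, defined and strongly elliptic on an open neighbourhood $\U$ of the zero section of $J^2V$. Then there is a smooth section $u$ with $j^2u$ in $\U$ such that $P(u)$ is analytic.
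\end{lemma}

\begin{proof}
Embed $M$ as a closed analytic submanifold of $\R^N$. Write $V$ as an analytic direct summand of $M\times\R^r$, with projection $\Pi$. Let $\mathcal A$ be the space of entire maps $\C^N\to\C^r$ that are real on $\R^N$. For $h\in\mathcal A$, the section $\Pi h$ of $V$ is analytic. Choose a continuous function $\varepsilon>0$ such that $\U$ contains all $2$-jets at $x$ of norm at most $\varepsilon(x)$. H\"older norms are measured in a fixed locally finite atlas.

Set $M_0=\emptyset$ and $M_l=M\cap\{|x|\le3l\}$ for $l\geq1$. Starting from $u_0=0$ and $h_0=0$, we construct compactly supported smooth sections $u_l$ and maps $h_l\in\mathcal A$ such that
\begin{enumerate}[(a)]
\item $P(u_l)=\Pi h_l$ near $M_l$,
\item $|j^2(u_{l+1}-u_l)|\le2^{-l-1}\varepsilon$ and $\|u_{l+1}-u_l\|_{C^{2,1/2}}\le2^{-l}$,
\item $|h_{l+1}-h_l|\le2^{-l}$ on the ball $\{|z|<l\}\subset\C^N$.
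\end{enumerate}

Suppose that $u_l$ and $h_l$ are given. Choose a relatively compact open set $\Omega\supset M_{l+1}$ with smooth boundary. By (a), there is a compactly supported smooth map $e\colon\R^N\to\R^r$ which equals $P(u_l)-\Pi h_l$ on $\overline\Omega$ and vanishes on $\{|x|<3l\}$. For $s>0$ set
\[
g_s(z)=(\pi s)^{-N/2}\int_{\R^N}\exp\Big(-\frac1s\sum_i(z_i-x_i)^2\Big)e(x)\,\diff x .
\]
Then $g_s\in\mathcal A$, and $g_s\to e$ in $C^1(\R^N)$ as $s\to0$. For $|z|<l$ and $|x|\geq3l$, the real part of $\sum(z_i-x_i)^2$ is at least $3l^2$. Hence $g_s\to0$ uniformly on $\{|z|<l\}$.

The sections $\Pi\kappa$, with $\kappa$ a real polynomial map, are dense in $L^2(\Omega,V)$. By Theorem \ref{thm:pde}(ii), there is therefore a finite dimensional space $K$ of such maps for which
\[
C_0^{2,1/2}(\overline\Omega,V)\oplus K\to C^{0,1/2}(\overline\Omega,V),\qquad(\delta,\kappa)\mapsto P(u_l+\delta)-\Pi\kappa,
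\]
has a surjective derivative at $0$, with finite dimensional kernel. This map is defined and continuously differentiable near $0$. Its value at $0$ is $P(u_l)$, which is the limit of $\Pi(h_l+g_s)$. For small $s$, the implicit function theorem gives $(\delta_s,\kappa_s)$, tending to $0$ with $s$, such that
\[
P(u_l+\delta_s)=\Pi(h_l+g_s+\kappa_s)\quad\text{on }\Omega .
\]
By Theorem \ref{thm:pde}(i), $\delta_s$ is smooth on $\Omega$. Fix a cut-off function $\chi$ with compact support in $\Omega$ and equal to $1$ near $M_{l+1}$. For small $s$, the choices $u_{l+1}=u_l+\chi\delta_s$ and $h_{l+1}=h_l+g_s+\kappa_s$ satisfy (a)--(c).

By (c), the $h_l$ converge to some $h\in\mathcal A$. By (b), the $u_l$ converge locally in $C^{2,1/2}$ to a section $u$ with $|j^2u|\le\varepsilon$. By (a), $P(u)=\Pi h$. Finally, $u$ is smooth by Theorem \ref{thm:pde}(i).
\end{proof}

\subsection{Elliptic gauge problems}

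\begin{definition}\label{def:gauge}
Let $V^{-1},V^0,V^1,V^2$ be analytic vector bundles over $M$, and let $q$ be a smooth section of $V^1$. An \emph{elliptic gauge problem} at $q$ consists of the following data, where $p$ denotes a section of $V^1$ with $1$-jet near $j^1q$:
\begin{enumerate}[(i)]
\item an analytic first order operator $F$ from $V^1$ to $V^2$, defined near $j^1q$,
\item linear first order operators $\ell_p\colon\Gamma(V^{-1})\to\Gamma(V^0)$ and $\ell_p\colon\Gamma(V^0)\to\Gamma(V^1)$, whose coefficients at $x$ are analytic functions of $j^1_xp$,
\item a smooth first order operator $G$ from $V^0$ to $V^1$, defined near the zero section of $J^1V^0$,
\end{enumerate}
such that
\begin{enumerate}
\item $\ell_p\circ\ell_p=0$ whenever $F(p)=0$,
\item $G(0)=q$, $G'_0=\ell_q$, and $F(G(u))=0$ whenever this is defined,
\item the symbol sequence of
\[
\Gamma(V^{-1})\xrightarrow{\ell_q}\Gamma(V^0)\xrightarrow{\ell_q}\Gamma(V^1)\xrightarrow{F'_q}\Gamma(V^2)
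\]
is exact at $V^0$ and $V^1$ for all $\zeta\neq0$.
\end{enumerate}
\end{definition}

One should think of $F=0$ as the equation, of $G(u)$ as the transform of the solution $q$ by a gauge parameter $u$, and of $V^{-1}$ as the symmetries between gauge parameters. The operator $G$ is not assumed to be analytic.

\begin{proposition}\label{prop:gauge}
Given an elliptic gauge problem and a neighbourhood $\U$ of the zero section of $J^2V^0$, there is a smooth section $u$ with $j^2u$ in $\U$ such that $G(u)$ is analytic.
\end{proposition}

\begin{proof}
Denote by $a_p$, $b_p$ and $c_p$ the symbols of $\ell_p$ on $V^{-1}$, of $\ell_p$ on $V^0$, and of $F'_p$. By condition (3), the maps $b_q^*b_q+a_qa_q^*$ and $b_qb_q^*+c_q^*c_q$ are positive definite for $\zeta\neq0$.

For a section $q_0$ of $V^1$ close to $q$, set
\[
P(u)=\ell_{q_0}^*\big(G(u)-q_0\big)+\ell_{G(u)}\big(\ell_q^*u\big)\in\Gamma(V^0).
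\]
Its value at $x$ is a smooth function of $j_x^2u$ and $j_x^2q_0$. For $q_0=q$, its linearisation at $u=0$ is $\ell_q^*\ell_q+\ell_q\ell_q^*$. Consider the two conditions
\begin{enumerate}[(a)]
\item $P$ is strongly elliptic at $j^2_xu$,
\item $b_pb_{q_0}^*+c_{q_0}^*c_p$ is invertible at $x$ for all $\zeta\neq0$, where $p=G(u)$.
\end{enumerate}
They are open conditions on $(j^2_xu,j^2_xq_0)$, and they hold at $(0,j^2_xq)$. By \S\ref{sec:anal}, we can choose an \emph{analytic} $q_0$ and shrink $\U$ so that they hold for all $2$-jets in $\U$.

Lemma \ref{lem:approx} now gives a smooth $u$ with $j^2u$ in $\U$ such that $h=P(u)$ is analytic. The section $p=G(u)$ satisfies $F(p)=0$, and so $\ell_p\circ\ell_p=0$. Applying $\ell_p$ to the equation $P(u)=h$ therefore removes the term containing $\ell_q^*u$. It follows that
\[
\ell_p\Big(\ell_{q_0}^*(p-q_0)-h\Big)+(F'_{q_0})^*F(p)=0,
\]
since both summands vanish. As $q_0$ and $h$ are analytic, the left hand side is an analytic second order operator from $V^1$ to $V^1$, applied to $p$. The coefficients of $\ell_p$ involve only first derivatives of $p$, so the symbol of the linearisation is $b_pb_{q_0}^*+c_{q_0}^*c_p$. This is invertible by (b). By Theorem \ref{thm:pde}(i), $p$ is analytic.
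\end{proof}

\section{Analyticity}\label{sec:analytic}

This section applies Proposition \ref{prop:gauge} first to the adjoint module, and then to the endomorphisms of a representation.

\subsection{The case of Lie $n$-algebroids}

\begin{theorem}\label{thm:analytic}
Every elliptic Lie $n$-algebroid is isomorphic to an analytic one. Hence it is the restriction of a holomorphic Lie $n$-algebroid on a Stein complexification of its base.
\end{theorem}

\begin{proof}
Choose analytic structures on $M$ and on the bundles $A_i$. The vector fields of degree $i$ on $\M$ are then the smooth sections of an analytic vector bundle $V^i$. Set
\[
q=\Q,\qquad F(p)=\tfrac12[p,p],\qquad\ell_p=[p,\cdot\,].
\]
These are as in (i) and (ii) of Definition \ref{def:gauge}. Condition (1) follows from the Jacobi identity. Since $F'_q=[\Q,\cdot\,]$, condition (3) is Lemma \ref{lem:symbol} for the adjoint module. It remains to construct a first order operator $G$ with $G(0)=\Q$ and $G'_0=[\Q,\cdot\,]$, such that $G(u)$ is a homological vector field isomorphic to $\Q$ for all small $u$. The theorem then follows from Proposition \ref{prop:gauge}.

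Fix a Riemannian metric on $M$ and connections $\nabla$ on the $A_i$. A vector field $u$ of degree $0$ restricts on functions to a complex vector field $u_M$ on $M$, called its base component. The derivation $u-\nabla_{u_M}$ is $C^\infty(M)$-linear.

\smallskip
\emph{Step 1: vector fields with real base component.} Let $r$ be a vector field of degree $0$ whose base component $v$ is real. If $r$ is small in the Whitney $C^1$ topology, then $\varphi_v(x)=\exp_x v(x)$ is a diffeomorphism. Let $\Pi_v$ be the automorphism of $\cin(\M)$ given by the pull-back along $\varphi_v$, followed by parallel transport back along the geodesics $s\mapsto\exp_x(sv(x))$. Set
\[
\Phi_r=\exp(r-\nabla_v)\circ\Pi_v,\qquad\Q_r=\Phi_r\circ\Q\circ\Phi_r^{-1}.
\]
For a fixed $f\in\cin(\M)$, the value of $\Phi_rf$ at $x$ is a smooth function of $r(x)\in V^0$. Moreover, $\frac{\diff}{\diff s}\big|_{s=0}\Phi_{sr}=r$. In a chart $(w^\alpha)$, the components of $\Q_r$ satisfy
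\[
\sum_\beta\Q_r(w^\beta)\,\frac{\partial(\Phi_rw^\alpha)}{\partial w^\beta}=\Phi_r(\Q w^\alpha).
\]
At a point $x$, this is a linear system for $\Q_r(x)\in V^1_x$. Its coefficients are smooth functions of $j_x^1r$, and its matrix is the identity when $j^1_xr=0$. Hence $r\mapsto\Q_r$ is a smooth first order operator. Its linearisation at $0$ is $r\mapsto-[\Q,r]$.

\smallskip
\emph{Step 2: changes of frame.} Let $\cR$ be a homological vector field on $\M$, and let $\lambda\in\Gamma(A_1)$. Define a $C^\infty(M)$-linear derivation $W=W_{\cR,\lambda}$ of degree $0$ as follows. It vanishes on $\Gamma(A_i^*)$ for $i\geq2$, and on $\tau\in\Gamma(A_1^*)$ it is given by
\[
W\tau=\sum_i\cR(x^i)\,\langle\tau,\nabla_i\lambda\rangle=\cR\langle\tau,\lambda\rangle-\sum_i\cR(x^i)\,\langle\nabla_i\tau,\lambda\rangle .
\]
Here $x^i$ are any local coordinates on $M$, and $\nabla_i=\nabla_{\partial/\partial x^i}$. Let $\Psi$ be the $C^\infty(M)$-linear algebra endomorphism of $\cin(\M)$ that equals $\id+W$ on $\Gamma(\A^*)$. Its value at $x$ depends smoothly on $\cR(x)$ and $j^1_x\lambda$, and it is invertible if $j^1\lambda$ is small. Set
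\[
\cR^\lambda=\Psi^{-1}\circ\cR\circ\Psi .
\]
Since $\cR^2=0$, the second formula for $W\tau$ gives
\begin{equation}\label{eq:noloss}
\cR(\Psi\tau)=\cR\tau+\sum_i\cR(x^i)\,\cR\langle\nabla_i\tau,\lambda\rangle .
\end{equation}
The right hand side contains no second derivatives of $\lambda$ and no derivatives of the components of $\cR$. The functions on $M$ and the generators of higher degree are fixed by $\Psi$. Therefore $\cR^\lambda(x)$ is a smooth function of $\cR(x)$ and $j^1_x\lambda$. The linearisation of $\lambda\mapsto\cR^\lambda$ at $0$ is $\lambda\mapsto[\cR,W_{\cR,\lambda}]$.

\smallskip
\emph{Step 3: the operator $G$.} Let $\hat\lambda$ be the contraction with $\lambda$, a vector field of degree $-1$, and set
\[
T(\lambda)=[\Q,\hat\lambda]-W_{\Q,\lambda}.
\]
For a function $f$ on $M$, one has $[\Q,f\hat\lambda]=\Q(f)\hat\lambda+f[\Q,\hat\lambda]$ and $W_{\Q,f\lambda}=\Q(f)\hat\lambda+fW_{\Q,\lambda}$. So $T$ is a vector bundle map $A_1\to V^0$. The base component of $T(\lambda)$ is $\rho(\lambda)$, and
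\[
[\Q,W_{\Q,\lambda}]=-[\Q,T(\lambda)].
\]
By ellipticity, there is an $\R$-linear bundle map $\mu\colon TM\to A_1$ with $\Ima\rho(\mu(v))=v$. For $u\in\Gamma(V^0)$, set
\[
\lambda=-\mu(\Ima u_M),\qquad r=-u-T(\lambda),\qquad G(u)=(\Q_r)^\lambda .
\]
Both $\lambda$ and $r$ depend pointwise on $u$, and the base component of $r$ is real. By Steps 1 and 2, $G$ is a smooth first order operator, and $G(u)$ is conjugate to $\Q$ by an automorphism of $\cin(\M)$ covering a diffeomorphism. Finally, $G(0)=\Q$ and
\[
G'_0(u)=-[\Q,r]-[\Q,T(\lambda)]=[\Q,u].\qedhere
\]
\end{proof}

\begin{remark}
Ellipticity cannot be omitted. Nirenberg \cite{Nir73} constructed a nowhere vanishing smooth complex vector field near $0\in\R^2$ whose only first integrals near $0$ are constant. It spans a complex Lie algebroid of rank one. By the Cauchy--Kovalevskaya theorem, this Lie algebroid is not isomorphic to an analytic one.
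\end{remark}

\subsection{The case of representations up to homotopy}

\begin{theorem}\label{thm:rep}
Let $\M$ be an analytic elliptic Lie $n$-algebroid.
\begin{enumerate}[(i)]
\item Every representation up to homotopy of $\M$ is isomorphic to an analytic one.
\item For an analytic representation, the inclusion of the complex of global analytic sections into that of global smooth sections is a quasi-isomorphism.
\end{enumerate}
Consequently, the DG category of representations up to homotopy of $\M$ is quasi-equivalent to that of germs along $M$ of holomorphic representations up to homotopy of $\M_\C$.
\end{theorem}

\begin{proof}
(i) Let $(\E,\D)$ be a representation. Choose an analytic structure and a degree preserving analytic connection $\nabla$ on $\E$. Let $\D_0$ be the operator that satisfies the Leibniz rule and equals $\rho^*\circ\nabla$ on $\Gamma(\E)$. Let $V^i$ be the bundle whose sections are the elements of degree $i$ of $\cin(\M)\otimes\Gamma(\underline{\End}(\E))$. Set
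\[
q=\D-\D_0,\qquad F(p)=(\D_0+p)^2,\qquad\ell_p=[\D_0+p,\cdot\,],\qquad G(u)=e^{-u}\circ\D\circ e^{u}-\D_0 .
\]
Both $G'_0$ and $F'_q$ equal $[\D,\cdot\,]$. By Lemma \ref{lem:symbol}, this is an elliptic gauge problem. Proposition \ref{prop:gauge} gives $u$ such that $e^{-u}\circ\D\circ e^u$ is analytic.

(ii) Let $q$ be a smooth homogeneous section such that $\eta=\D q$ is analytic. Let the $V^i$ be the homogeneous parts of the representation, indexed so that $q\in\Gamma(V^1)$. Then $F(p)=\D p-\eta$, $\ell_p=\D$ and $G(u)=q+\D u$ form an elliptic gauge problem. So $q+\D u$ is analytic for some smooth $u$. The case $\eta=0$ shows that the inclusion is surjective in cohomology, and the general case shows that it is injective.

The last statement follows from (i), and from (ii) applied to $\underline{\Hom}(\E,\underline F)$.
\end{proof}

\section{The local normal form}\label{sec:local}

This section answers the question from the introduction. After Theorem \ref{thm:analytic}, the existence of the normal form is a problem in holomorphic geometry. Its uniqueness requires one more gauge problem.

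\subsection{Holomorphic splitting}

\begin{lemma}\label{lem:split}
Let the anchor of a holomorphic Lie $n$-algebroid have rank $\nu$ at a point $x$.
\begin{enumerate}[(i)]
\item There is a holomorphic chart $(y^1,\ldots,y^\nu,\theta^1,\ldots,\theta^\nu,w^\alpha)$ centred at $x$ in which $\Q$ has the form \eqref{eq:model}. The anchor of $\sum X^\alpha(w)\,\partial/\partial w^\alpha$ vanishes at the origin.
\item In any chart in which $\Q$ has the form \eqref{eq:model}, every holomorphic representation has, near the origin, a homogeneous module basis $(e_b)$ such that $\D e_b=\sum_c\omega_b^c(w)e_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose coordinates $(y,z)$ centred at $x$ such that the elements $\theta^i=\Q y^i$, for $1\le i\le\nu$, are linearly independent at $x$. Complete them to a chart $(y,\theta,w)$ with $w=(z,\xi)$. Then $\Q$ has the form \eqref{eq:model}, except that the $X^\alpha$ may depend on $y$ and $\theta$.

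Suppose inductively that the $X^\alpha$ do not involve the pairs $(y^l,\theta^l)$ with $l<i$. Set
\[
\iota=\pd{\theta^i},\qquad\cL=[\Q,\iota]=\pd{y^i}+\sum_\alpha\iota(X^\alpha)\pd{w^\alpha}.
\]
The coefficients of $\cL$ involve neither $\theta^i$ nor the earlier pairs. In each degree, $\cL f=0$ is a finite linear first order system for the coefficients of $f$, solved for their derivatives in $y^i$. The Cauchy--Kovalevskaya theorem gives functions $\tilde w^\alpha$ with $\cL\tilde w^\alpha=0$ and $\tilde w^\alpha=w^\alpha$ on $\{y^i=0\}$, which again involve neither $\theta^i$ nor the earlier pairs.

Then $(y,\theta,\tilde w)$ is a chart near $x$. In it, $\iota$ and $\cL$ are the coordinate vector fields of $\theta^i$ and $y^i$. Since
\[
\iota\Q\tilde w^\alpha=\cL\tilde w^\alpha-\Q\iota\tilde w^\alpha=0\qquad\text{and}\qquad\cL\Q\tilde w^\alpha=\Q\cL\tilde w^\alpha=0,
\]
the new components $\Q\tilde w^\alpha$ do not involve $(y^i,\theta^i)$. They do not involve the earlier pairs either. After $\nu$ steps, $\Q$ has the form \eqref{eq:model}. The first summand already contributes $\nu$ to the rank of the anchor at $x$, so the anchor of the second one vanishes there.

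(ii) Suppose that the matrix $\omega$ of $\D$ in a basis $(e_b)$ does not involve the pairs with $l<i$. Extend $\iota$ to the module by $\iota e_b=0$, and set $\cL=[\D,\iota]$. This operator covers $\partial/\partial y^i$, and $\cL e_b=\sum\iota(\omega_b^c)e_c$. Solving a linear ordinary differential equation in $y^i$ gives a basis $(\tilde e_b)$ with $\cL\tilde e_b=0$, whose coefficients involve neither $\theta^i$ nor the earlier pairs. As above, $\iota\D\tilde e_b=\cL\D\tilde e_b=0$. So the new matrix does not involve the pairs with $l\le i$, and the claim follows by induction.
\end{proof}

\subsection{Existence of the holomorphic model}

\begin{theorem}\label{thm:normal}
Let $\M$ be an elliptic Lie $n$-algebroid over a manifold of dimension $d$, whose anchor has rank $\nu$ at $x$. Set $m=d-\nu$ and $k=2\nu-d$. Then there is a holomorphic Lie $n$-algebroid $\N$ near $0\in\C^m$, with anchor vanishing at $0$, such that the germ of $\M$ at $x$ is isomorphic to the germ of $\N^{(k)}$ at the origin.
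\end{theorem}

\begin{proof}
By Theorem \ref{thm:analytic}, we may assume that $\M$ is analytic. Apply Lemma \ref{lem:split}(i) to $\M_\C$ at $x$, and let $\N$ be defined by $\sum X^\alpha(w)\,\partial/\partial w^\alpha$. Restrict the functions $\theta^i$ and $w=(z^j,\xi^a)$ to $M$. Then $(\theta,\xi)$ are free generators of $\cin(\M)$ near $x$, and
\begin{equation}\label{eq:hol}
\Q w^\alpha=X^\alpha(w).
\end{equation}
The covectors $\diff z^1,\ldots,\diff z^m$ form a basis of $\ker\rho_x^*$, and the $\theta^i(x)$ form a basis of the image of $\rho_x^*$.

By ellipticity, $\ker\rho_x^*$ meets its complex conjugate trivially. So the $\diff z^j$ and $\diff\bar z^j$ are linearly independent at $x$. Choose real functions $t^1,\ldots,t^k$ such that $(z,t)$ is a coordinate system centred at $x$, with values in $\C^m\times\R^k$. Set $\tilde y=(\bar z,t)$ and $\tilde\theta^i=\Q\tilde y^i$. The $\diff\tilde y^i$ span a complement of $\ker\rho^*_x$, so the $\tilde\theta^i(x)$ form another basis of the image of $\rho_x^*$. Hence $(\tilde\theta,\xi)$ are also free generators near $x$. The equations $\Q\tilde y^i=\tilde\theta^i$, $\Q\tilde\theta^i=0$ and \eqref{eq:hol} say that $\M$ equals $\N^{(k)}$ in this chart.
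\end{proof}

\subsection{Uniqueness of the holomorphic model}

\begin{theorem}\label{thm:unique}
The germ of $\N$ at $0$ in Theorem \ref{thm:normal} is determined, up to holomorphic isomorphism, by the germ of $\M$ at $x$.
\end{theorem}

\begin{proof}
Let $\N$ and $\N'$ be two models. Identify $\M$ near $x$ with $\N^{(k)}$, with its chart $(y,\theta,w)$ and its analytic structure. Let $(w'^\alpha)$ be the chart of $\N'$, with degrees $|\alpha|$. Write the homological vector field of $\N'$ as $\sum Y^\alpha\partial_\alpha$, where the $\partial_\alpha$ are left derivatives.

Let $V^i$ be the bundle whose sections are the families $\eta=(\eta^\alpha)$ with $\eta^\alpha\in\cin(\M)$ of degree $|\alpha|+i-1$. The second normal form expresses the $w'^\alpha$ as smooth functions $q^\alpha$ on $\M$, and so it defines a section $q$ of $V^1$. For $p\in\Gamma(V^1)$ near $q$ and $\eta\in\Gamma(V^i)$, set
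\[
F(p)^\alpha=\Q p^\alpha-Y^\alpha(p),\qquad(\ell_p\eta)^\alpha=\Q\eta^\alpha+(-1)^i\sum_\beta\eta^\beta\,(\partial_\beta Y^\alpha)(p).
\]
These operators are analytic, because the $Y^\alpha$ are holomorphic. One has $F(q)=0$ and $F'_p=\ell_p$. The symbol of $\ell_p$ is the multiplication by $\rho^*\zeta$, so the symbol sequence is exact. Differentiating the identity $\sum_\gamma Y^\gamma\partial_\gamma Y^\alpha=0$ gives
\[
\sum_\gamma(\partial_\beta Y^\gamma)(\partial_\gamma Y^\alpha)+(-1)^{|\beta|}\sum_\gamma Y^\gamma\partial_\gamma\partial_\beta Y^\alpha=0,
\]
and therefore
\begin{equation}\label{eq:square}
(\ell_p\ell_p\eta)^\alpha=-\sum_{\beta,\gamma}(-1)^{|\beta|}\,\eta^\beta\,F(p)^\gamma\,(\partial_\gamma\partial_\beta Y^\alpha)(p).
\end{equation}
In particular, $\ell_p\circ\ell_p=0$ if $F(p)=0$.

For $u\in\Gamma(V^0)$, define $G(u)=p_1$, where
\[
\frac{\diff}{\diff s}p_s=\ell_{p_s}u,\qquad p_0=q .
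\]
At each point this is an ordinary differential equation in the fibre of $V^1$, with the $1$-jet of $u$ as a parameter. So $G$ is a smooth first order operator, defined near the zero section, with $G(0)=q$ and $G_0'=\ell_q$. By \eqref{eq:square}, the derivative $\frac{\diff}{\diff s}F(p_s)=\ell_{p_s}\ell_{p_s}u$ is pointwise linear in $F(p_s)$. Hence $F(G(u))=0$.

This is an elliptic gauge problem. Proposition \ref{prop:gauge} gives an analytic solution $p=G(u)$ of $F(p)=0$, whose $1$-jet at the origin is as close as desired to that of $q$. The components of $p_s$ of degree $0$ move along the anchor of $\N'$, which vanishes at $0$. So they still vanish at the origin.

Extend $p$ holomorphically in $(z,y)$, and let $\psi^\alpha(w)$ be the restriction of $p^\alpha$ to $y=\theta=0$. The ideal generated by $y$ and $\theta$ is preserved by $\Q$. Hence $F(p)=0$ implies that $\psi$ is a morphism of holomorphic Lie $n$-algebroids from $(\N,0)$ to $(\N',0)$.

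The linear part of $\psi$ at $0$ consists of the values at the origin of the matrices $(\partial p^j/\partial z^l)$ and $(\partial p^a/\partial\xi^b)$, with $\xi'^a$ and $\xi^b$ of equal degree. The corresponding matrices for $q$ are square and invertible. Indeed, both normal forms give a basis of $\ker\rho_x^*$ in degree $0$, a basis of the cokernel of $\rho_x^*$ in degree $1$, and a basis of the generators modulo products in higher degrees. So the matrices for $p$ are invertible too, and $\psi$ is an isomorphism of germs.
\end{proof}

\subsection{Representations in the normal form}

A holomorphic representation of $\N$, given in a basis by $\D e_b=\sum\omega_b^c(w)e_c$, defines by the same formula a representation of $\N^{(k)}$, called its \emph{pull-back}.

\begin{theorem}\label{thm:localrep}
Let $\N$ be a holomorphic Lie $n$-algebroid near $0\in\C^m$. Every representation up to homotopy of $\N^{(k)}$ is isomorphic near the origin to the pull-back of a holomorphic representation of $\N$. The pull-back is a quasi-equivalence between the DG categories of germs of representations.
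\end{theorem}

\begin{proof}
By Theorem \ref{thm:rep}(i), a representation is isomorphic to an analytic one. Extend it to the complexification, apply Lemma \ref{lem:split}(ii), and restrict the resulting basis. This proves the first claim.

The germs of sections of a pull-back form the total complex of a double complex, in which one differential is $\sum\theta^i\partial/\partial y^i=\bar\partial+\diff_t$. The degree in $\theta$ is bounded. By the Dolbeault and Poincar\'e lemmas, the cohomology of $\bar\partial+\diff_t$ is concentrated in $\theta$-degree $0$, where it consists of the germs of holomorphic sections. So the pull-back is a quasi-isomorphism on germs of sections. Applying this to $\underline{\Hom}(\E,\underline F)$ proves the second claim.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The set where the anchor of an elliptic Lie $n$-algebroid has rank at most a given number is locally the product of a complex analytic set with $\R^k$. The same holds for the differential $\partial\colon\E\to\E$ of each representation up to homotopy.
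\item The adjoint module of $\N^{(k)}$ is the direct sum of the pull-back of the adjoint module of $\N$ and the contractible submodule spanned by the $\partial/\partial\theta^i$ and $\partial/\partial y^i$. This submodule is closed under the bracket. It plays the role of an ideal, with quotient $\N$.
\end{enumerate}
\end{remark}

\section{Applications}\label{sec:appl}

This section gives three consequences that can be stated without graded manifolds. The first one uses Lie $n$-algebroids of arbitrary degree.

\subsection{Singular foliations}

A \emph{complex singular foliation} on $M$ is a locally finitely generated sheaf $\mathcal F$ of $C^\infty(M,\C)$-modules of complex vector fields which is closed under the Lie bracket. It is \emph{elliptic} if no non-zero real covector annihilates it. It is \emph{holomorphic at $x$} if there are coordinates $(z,t)\in\C^m\times\R^k$ near $x$ in which $\mathcal F$ is generated by the $\partial/\partial\bar z^j$, the $\partial/\partial t^l$, and finitely many holomorphic vector fields $\sum h^j(z)\,\partial/\partial z^j$.

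\begin{theorem}\label{thm:fol}
An elliptic complex singular foliation is holomorphic at $x$ if and only if it has, near $x$, a resolution of finite length by free modules of finite rank.
\end{theorem}

\begin{proof}
Suppose that such a resolution exists over an open set $U$. The sheaves are fine, so their sections form a free resolution of the Lie--Rinehart algebra $\mathcal F(U)$ over $C^\infty(U,\C)$. Every free resolution of a Lie--Rinehart algebra carries a Lie $\infty$-algebroid structure whose anchor is induced by the augmentation \cite{LL}; see \cite{LLS} for singular foliations. Here this is an elliptic Lie $n$-algebroid, and the image of its anchor is $\mathcal F|_U$. By Theorem \ref{thm:normal} and \eqref{eq:model}, $\mathcal F$ has generators of the required form.

Conversely, suppose that $\mathcal F$ is holomorphic at $x$. Let $\mathcal G$ be the sheaf of $\mathcal O_{\C^m}$-modules generated by the given holomorphic vector fields. By Oka's coherence theorem and the syzygy theorem, it has a finite free resolution near the origin. The ring of smooth germs is flat over the ring of analytic germs \cite[Chapter VI]{Mal66}, and the latter is flat over the ring of holomorphic germs in $z$. Tensoring therefore gives a finite free resolution of the smooth module generated by $\mathcal G$. The sheaf $\mathcal F$ is the direct sum of this module and a free one.
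\end{proof}

\subsection{Dirac structures in Courant algebroids}

A \emph{complex Courant algebroid} is a complex vector bundle $E$ with a non-degenerate symmetric bilinear pairing, an anchor $\rho\colon E\to T_\C M$ and a bracket, subject to the usual axioms. That is, $[e,\cdot\,]$ is a derivation of the bundle over $\rho(e)$, it is a derivation of the pairing and of the bracket, and $[e,e']+[e',e]=\rho^*\diff\langle e,e'\rangle$. The standard consequences are
\[
\rho\circ\rho^*=0,\qquad[\rho^*\diff f,e]=0,\qquad[e,\rho^*\diff f]=\rho^*\diff(\rho(e)f).
\]
A \emph{Dirac structure} is a subbundle $L=L^\perp$ whose sections are closed under the bracket. It is a complex Lie algebroid. In coordinates $(z,t)$, let $\cV$ be the bundle spanned by the $\partial/\partial y^i$, where $y=(\bar z,t)$, and let $\pr(z,t)=z$.

\begin{theorem}\label{thm:dirac}
Let $L$ be an elliptic Dirac structure in a complex Courant algebroid $E$. Near each point there are coordinates $(z,t)$, a holomorphic Courant algebroid $\mathsf E$ in the variables $z$, and a holomorphic Dirac structure $\mathsf L\subset\mathsf E$, such that
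\[
E=(\cV\oplus\cV^*)\oplus\pr^*\mathsf E,\qquad L=\cV\oplus\pr^*\mathsf L .
\]
The two summands of $E$ are orthogonal. The first has its natural pairing and anchor. On holomorphic sections of $\mathsf E$, the structure is that of $\mathsf E$. The sections $\partial/\partial y^i$ and $\diff y^i$ have zero brackets with each other and with the holomorphic sections of $\mathsf E$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:normal} for $L$ gives coordinates $(z,t)$ and sections $f_i$ of $L$, dual to the $\theta^i$, with $\rho(f_i)=\partial/\partial y^i$ and $[f_i,f_j]=0$. Set $g^i=\rho^*\diff y^i$. Then $\langle f_i,f_j\rangle=\langle g^i,g^j\rangle=0$ and $\langle f_i,g^j\rangle=\delta_i^j$, and all brackets among these sections vanish. They span a copy of $\cV\oplus\cV^*$. Let $C$ be its orthogonal complement.

The commuting operators $[f_i,\cdot\,]$ annihilate the $f_j$ and $g^j$, so they preserve $\Gamma(C)$ and define a flat $\cV$-connection on $C$. Apply Theorem \ref{thm:localrep} with $\N=\C^m$, without generators of positive degree. It shows that $C$ has a parallel frame. Thus $C=\pr^*\mathsf E$, where the holomorphic sections of $\mathsf E$ are the parallel sections of $C$.

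Let $c$ and $c'$ be parallel. Since $\langle c,f_i\rangle=0$ and $\rho(c)y^i=\langle c,g^i\rangle=0$, one has $[c,f_i]=[c,g^i]=0$. Hence $[c,c']$ lies in $\Gamma(C)$, and it is parallel by the Jacobi identity. The function $\langle c,c'\rangle$ is annihilated by $\cV$, so it is holomorphic in $z$ and independent of $t$. The vector field $\rho(c)$ annihilates the $y^i$ and commutes with the $\partial/\partial y^i$, so it is a holomorphic vector field in $z$. For a holomorphic function $h(z)$, the section $\rho^*\diff h$ lies in $C$ and is parallel. Therefore $\mathsf E$ is a holomorphic Courant algebroid.

Finally, $L$ contains the $f_i$ and is orthogonal to them, so $L=\cV\oplus(L\cap C)$. The bundle $L\cap C$ equals its orthogonal in $C$ and is preserved by the connection. So it is the pull-back of a holomorphic subbundle $\mathsf L$, which is a Dirac structure because $L$ is one.
\end{proof}

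For generalised complex structures, this statement follows from Bailey's theorem \cite{Bailey}, which also keeps track of the real structure of $E$. Theorem \ref{thm:dirac} requires no real structure, and $E$ need not be exact or regular.

\subsection{Generalised complex manifolds}

Let $H$ be a closed real $3$-form on $M$. Equip $\mathbb TM=TM\oplus T^*M$ with the pairing $\langle v+\alpha,v'+\alpha'\rangle=\alpha(v')+\alpha'(v)$ and the bracket
\[
[v+\alpha,v'+\alpha']=[v,v']+\pounds_v\alpha'-i_{v'}\diff\alpha+i_{v'}i_vH .
\]
A \emph{generalised complex structure} is a Dirac structure $L\subset\mathbb T_\C M$ with $L\cap\overline L=0$ \cite{Gualtieri}. It is an elliptic Lie algebroid. A real $2$-form $B$ acts by $e^B(v+\alpha)=v+\alpha+i_vB$, and this carries the bracket of $H+\diff B$ to that of $H$. For symplectic manifolds, the following theorem is due to Kutzschebauch and Loose \cite{KL}.

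\begin{theorem}\label{thm:gc}
Every generalised complex manifold is isomorphic, by a diffeomorphism and a real $B$-field transformation, to one for which $M$, $H$ and $L$ are analytic. Hence it is the restriction of a holomorphic Dirac structure on a Stein manifold.
\end{theorem}

\begin{proof}
Fix an analytic structure on $M$. By Theorem \ref{thm:rep}(ii) for the de Rham complex, we may assume after a $B$-field transformation that $H$ is analytic. By \S\ref{sec:anal}, there is an analytic subbundle $L_0=L_0^\perp$ so close to $L$ that both $L_0$ and $L$ are transverse to $\overline{L_0}$.

The maximal isotropic subbundles transverse to $\overline{L_0}$ are the graphs $L_p$ of the sections $p$ of $\wedge^2L_0^*$. Identify $L_p$ with $L_0$ by the projection along $\overline{L_0}$. Write $L=L_q$ and set $V^i=\wedge^{i+1}L_0^*$. Define
\[
F(p)(a,b,c)=\langle[a,b],c\rangle\qquad\text{for }a,b,c\in\Gamma(L_p).
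\]
Let $\ell_p$ be given by the Koszul formula for the anchor of $L_p$ and for the bracket projected to $L_p$ along $\overline{L_0}$. If $F(p)=0$, then $L_p$ is a Dirac structure and $\ell_p\circ\ell_p=0$. Differentiating $F$ and using the Courant algebroid axioms gives $F'_q=\ell_q$. The symbol sequence is exact by Lemma \ref{lem:symbol}.

Since $L\cap\overline L=0$, each $u\in\Gamma(V^0)$ can be written as $u=-\langle e,\cdot\,\rangle|_L$ for a unique real section $e=v+\alpha$ of $\mathbb TM$. For small $u$, set
\[
\gamma(s,x)=\exp_x(sv(x)),\qquad\varphi=\gamma(1,\cdot\,),\qquad B=\int_0^1\big(i_{\partial/\partial s}\gamma^*H\big)\,\diff s-\diff\alpha .
\]
Then $\diff B=\varphi^*H-H$, so $\Theta_e=e^B\circ\varphi^*$ is an automorphism of the Courant algebroid. Define $G(u)$ by $L_{G(u)}=\Theta_e(L)$. Its value at $x$ is a smooth function of $j_x^1u$, and $F(G(u))=0$. The derivative of $\Theta_{se}$ at $s=0$ is $[e,\cdot\,]$. Hence, for $a,b\in\Gamma(L)$,
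\[
G'_0(u)(a,b)=\langle[e,a],b\rangle=-\rho(a)\langle e,b\rangle+\rho(b)\langle e,a\rangle+\langle e,[a,b]\rangle=(\ell_qu)(a,b).
\]
This is an elliptic gauge problem, and Proposition \ref{prop:gauge} gives $e$ such that $\Theta_e(L)$ is analytic.
\end{proof}

\end{document}
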